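\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bOh}{\mathbf{0}}
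\newcommand{\ft}{\mathfrak{t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tbad}{T_{\textnormal{bad}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\Int}{int}
\newcommand{\singgen}{\sing_{\textnormal{gen}}}

\title[Exceptional leaves and smooth dependence]{Generic mean curvature flow: a sharp count of the exceptions and smooth dependence through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in a foliation of a region of $\RR^3$ by closed surfaces of genus $g$, at most $g$ leaves develop a singularity that is not spherical or cylindrical under mean curvature flow. The bound is sharp, and the exceptional leaves are exactly those at which a homological invariant jumps. We also show, in every dimension, that a flow with only spherical and cylindrical singularities depends smoothly on its initial hypersurface for all time, even if the singularities are degenerate or not isolated. Consequently, the viscosity solution of the level set equation that describes such a foliation is a classical solution for all time, outside at most $g$ of its levels.
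\end{abstract}

\maketitle

\section{Introduction}

Hypersurfaces $M(t) \subset \RR^{n+1}$ with unit normal $\nu$ and mean curvature $H = \operatorname{div}\nu$ move by mean curvature flow when
\begin{equation} \label{eq:mcf}
\left(\tfrac{\partial}{\partial t} \bx \right)^{\perp} = -H\nu.
\end{equation}
A closed hypersurface cannot do so smoothly forever, and one continues past the singularities with a weak solution. We use two kinds. A \emph{flow} will mean a cyclic, unit-regular, integral Brakke flow. We also use viscosity solutions of the level set equation
\begin{equation} \label{eq:lse}
u_t = |\nabla u| \operatorname{div} \frac{\nabla u}{|\nabla u|},
\end{equation}
which moves all the leaves of a foliation at once. Section \ref{sec:background} reviews both.

Call a closed embedded hypersurface \emph{generic} if it admits a flow whose singularities are all multiplicity-one spheres and cylinders. That flow is then the only one. Huisken conjectured that such hypersurfaces deserve the name. In $\RR^3$ this is a theorem. Following the work of Colding--Minicozzi \cite{CM12}, it was proved by Chodosh--Choi--Mantoulidis--Schulze \cite{CCMS1, CCS} and Bamler--Kleiner \cite{BK23}. A shorter argument in \cite{CCMS2} shows that the generic surfaces form an open dense set on which the flow depends continuously on its initial surface.

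This leaves two basic questions about mean curvature flow as a dynamical system. What is the set of nongeneric surfaces? And, away from that set, do the singularities destroy the smooth dependence on initial data that holds for short times? We answer both.

The first answer is topological. Let $M = \partial K \subset \RR^3$ be a closed embedded surface of genus $g$, where $K$ is compact and genus is summed over components. Let $u$ solve \eqref{eq:lse} with $u(\cdot,0)$ negative in $\Int K$ and positive outside $K$. Set
\begin{equation} \label{eq:iota}
\iota(M) := \dim \ker \big( H_1(\Int K; \QQ) \to H_1(\{u<0\};\QQ) \big) \in \{0, 1, \ldots, g\},
\end{equation}
where $\{u<0\}$ is regarded as a subset of spacetime. Thus $\iota(M)$ counts the loops inside $M$ that the flow eventually fills in.

\begin{theorem} \label{theo:count}
Let $M_s = \partial K_s \subset \RR^3$, $s \in (-1,1)$, be a smooth family of closed embedded surfaces of genus $g$, with $K_{s_1} \subset \Int K_{s_2}$ whenever $s_1 < s_2$.
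\begin{enumerate}
\item[(a)] The function $s \mapsto \iota(M_s)$ is nondecreasing, and $M_s$ is generic if and only if this function is constant near $s$. In particular, at most $g$ of the surfaces $M_s$ are nongeneric.
\item[(b)] For each $s$, let $\cM_s$ be a limit of the flows of generic surfaces $M_\sigma$ as $\sigma \downarrow s$. Then
\[ \sum_{s \in (-1,1)} \ \sum_{X} \genus(X) \leq g. \]
Here $X$ runs over all singular points of $\cM_s$ that are not spherical or cylindrical, and $\genus(X) \geq 1$ is the least genus of a tangent flow at $X$.
\end{enumerate}
\end{theorem}

The second answer holds in every dimension $n \geq 2$. At a regular spacetime point $X$ of a flow, put
\begin{equation} \label{eq:scale}
r(X) := (1+|H(X)|)^{-1},
\end{equation}
and write $P(X,\rho)$ for the parabolic ball of radius $\rho$ about $X$.

\begin{theorem} \label{theo:smooth}
Let $M_a \subset \RR^{n+1}$, $a \in \RR^d$, be a smooth family of closed embedded hypersurfaces, with $M_0$ generic. Then, for $a$ near $0$, the regular part of the flow $\cM_a$ of $M_a$ depends smoothly on $a$ for all time.

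More precisely, there are constants $c>0$ and $C_{j,k,l}$ with the following property. Let $|a|<c$, $X = (\bx_0,t_0) \in \reg \cM_a$, and $r = r(X)$. Let $\by$ be Euclidean coordinates on the tangent plane at $X$, centered at $\bx_0$. Then there is a smooth function $h(\by,t,b)$, defined for $|\by|<cr$, $|t-t_0|<c^2r^2$, $t \geq 0$, $|b-a|<cr^2$, such that the graph of $h(\cdot,\cdot,b)$ lies in $\reg \cM_b$ and contains $\supp \cM_b \cap P(X,cr)$, and
\begin{equation} \label{eq:smooth}
|\partial_\by^j \, \partial_b^k \, \partial_t^l \, h| \leq C_{j,k,l} \, r^{1-j-2k-2l}.
\end{equation}
\end{theorem}

The singularities in Theorem \ref{theo:smooth} may be degenerate, and there may be uncountably many of them. Applying the theorem to the leaves of a foliation, we obtain the optimal regularity of solutions to \eqref{eq:lse}. The general theory \cite{ES, CGG} only makes these solutions Lipschitz.

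\begin{theorem} \label{theo:levelset}
Let $u$ solve \eqref{eq:lse} on $\RR^{n+1} \times [0,\infty)$, with $u(\cdot,0)$ smooth and constant outside a compact set. Let $s$ be a regular value of $u(\cdot,0)$ whose level set is generic. Then, for some $\eps>0$, the following hold on the spacetime region $\{|u-s|<\eps\}$.
\begin{enumerate}
\item[(a)] The function $u$ is $C^1$, and $\nabla u$ is locally Lipschitz in $\bx$, uniformly in $t$.
\item[(b)] The zeros of $\nabla u$ are the singular points of the level sets, and $u$ is $C^\infty$ elsewhere.
\item[(c)] At a singular point modeled on $\SS^k \times \RR^{n-k}$, we have $u_t \neq 0$ and $u$ is twice differentiable in $\bx$, with $\nabla^2 u = \tfrac1k u_t \, \mathsf{P}$. Here $\mathsf{P}$ is the projection onto the orthogonal complement of the axis. In particular, $u_t = \Delta u - \nabla^2 u(e,e)$ for every unit vector $e$ in the range of $\nabla^2 u$.
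\end{enumerate}
\end{theorem}

\begin{remark} \label{rema:implications}
We record some consequences, and the senses in which the theorems are sharp.
\begin{enumerate}
\item[(a)] In $\RR^3$, consider an interval of regular values of $u(\cdot,0)$ whose level sets have genus $g$. By Theorems \ref{theo:count} and \ref{theo:levelset}, $u$ is a classical solution for all time near all but at most $g$ of these levels. For spheres there are no exceptions.
\item[(b)] Near any surface of genus $g$, the set of nongeneric surfaces \emph{equals} a union of at most $g$ Lipschitz hypersurfaces in the space of surfaces. See Corollary \ref{coro:walls}.
\item[(c)] The bound $g$ is attained. Take $g$ disjoint copies of Angenent's shrinking torus \cite{Angenent} and distinct small numbers $s_1, \ldots, s_g$. For $s$ in a small interval containing them, replace the $j$-th torus by its parallel surface at signed distance $s-s_j$.
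\item[(d)] If $\cM_0$ has no singular point at time $t$, then $a \mapsto \cM_a(t)$ is a smooth family of closed hypersurfaces near $a=0$, whatever changes of topology occurred before time $t$.
\item[(e)] Round spheres show that the exponents in \eqref{eq:smooth} cannot be improved. Ilmanen's mean convex example \cite{Ilmanen92} shows that $u$ need not be $C^2$ in Theorem \ref{theo:levelset}.
\end{enumerate}
\end{remark}

\subsection{Other works}
We rely on the multiplicity-one theorem \cite{BK23}, Brendle's classification of shrinkers of genus zero \cite{Brendle}, and White's topological monotonicity \cite{White95}. We also rely on the mean convex neighborhood theorem, proved by Choi--Haslhofer--Hershkovits \cite{CHH} in $\RR^3$ and by Bamler--Lai \cite{BL} in general.

Three ideas are adapted from elsewhere. Chu--Sun \cite{ChuSun} followed homology classes of the complement along a flow, and used this to find a nongeneric member of certain families of tori. The implication ``$\iota$ jumps $\Rightarrow$ nongeneric'' is of the same nature, while our count comes from the reverse implication. Barriers made from time translates of a flow appear in work of Hershkovits--White \cite{HW} and Sz\'ekelyhidi \cite{Sz}. Finally, Bamler--Kleiner \cite{BK22} proved the uniqueness of Ricci flow through singularities by weighting a linearized solution with a power of the curvature and appealing to a vanishing theorem on the singularity models. Proposition \ref{prop:weighted} follows that scheme.

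\subsection{The linking argument}
A nongeneric shrinker in $\RR^3$ has positive genus. Shortly before it appears on the leaf $\{u=s\}$, there are therefore two tiny linked loops, one on each side of the leaf. White's theorem carries them back to time zero, where they are still linked. Since the loops were tiny and $u$ is continuous, the inner one bounds in $\{u<s+\eps\}$ and the outer one bounds in $\{u>s-\eps\}$. Linked loops cannot bound disjoint chains in spacetime, so the inner loop does not bound in $\{u<s-\eps\}$. Hence $\iota$ jumps at $s$. The instability of the shrinker plays no role.

\subsection{The weighted estimate}
Formally, the $k$-th derivative of the flow in the parameter solves an inhomogeneous Jacobi equation whose source grows like $r^{-2k-1}$. For large $k$ this is far from integrable. However, we show that a disturbance in the region $\{r \approx \rho\}$ has an effect of size $O(\rho^N)$ on the rest of the flow, for every $N$. We use this to approximate the flows $\cM_b$, $|b-a| \leq \delta$, by polynomials in $b$, to any order in $\delta$. The region $\{r \lesssim \sqrt\delta\}$, where the flows may differ even topologically, is discarded.

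\subsection{Comparison}
The density-drop argument of \cite{CCMS2} gives no bound on the number of exceptional leaves. The genus-drop argument bounds the number of nongeneric points of a \emph{single} outermost flow by $g$ \cite[Theorem 1.9]{BK23}. Theorem \ref{theo:count} gives the same bound for the whole foliation.

Daniels-Holgate--Hershkovits--Sz\'ekelyhidi \cite{DHS} control perturbations to first order across nondegenerate singularities. We know of no earlier result on higher derivatives past a singular time. For the arrival time of a mean convex flow, Theorem \ref{theo:levelset}(c) is due to Colding--Minicozzi \cite{CM16}. There the leaves are time translates of one another, so regularity across the leaves is automatic at regular points. For general surfaces in $\RR^3$, the same authors \cite{CM26} recently bounded $\nabla^2u$ along one level up to its first singular time, and announced twice differentiability at that time. Their results include nongeneric first singularities, which ours do not. Ours hold for all time and in every dimension.

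We do not prove Huisken's conjecture for $n \geq 3$, and the linking argument is specific to $\RR^3$. In higher dimensions, Theorems \ref{theo:smooth} and \ref{theo:levelset} apply wherever genericity is known, for example to mean convex hypersurfaces and to the low-entropy hypersurfaces produced in \cite{CMS}.

\subsection{Organization}
Section \ref{sec:background} fixes notation, and Section \ref{sec:ingredients} states the results we quote. Section \ref{sec:barriers} constructs the barriers. Theorems \ref{theo:count}, \ref{theo:smooth}, and \ref{theo:levelset} are proved in Sections \ref{sec:count}, \ref{sec:smooth}, and \ref{sec:levelset}.

\section{Background} \label{sec:background}

\subsection{Spacetime}
For $X = (\bx,t)$ we write $\ft(X) = t$ and $P(X,\rho) = B_\rho(\bx) \times (t-\rho^2,t+\rho^2)$. To \emph{rescale about $X$ by $\rho$} is to apply the map $(\bx',t') \mapsto (\rho^{-1}(\bx'-\bx), \rho^{-2}(t'-t))$.

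\subsection{Brakke flows}
See \cite{Ilmanen94} and \cite[Section 2]{CCMS2} for the definition of cyclic, unit-regular, integral Brakke flows. Every closed embedded hypersurface admits one. We write $\supp \cM$ for the spacetime support, $\reg \cM$ for the part where $\cM$ is smooth with multiplicity one, and $\sing \cM$ for the rest. Points of the smooth initial hypersurface count as regular. Unit-regularity means that a point of Gaussian density $\Theta_\cM(X) = 1$ has a full parabolic neighborhood in which $\cM$ is regular.

We use the following standard facts \cite{Ilmanen94, White05, SW}. A sequence of flows with bounded area ratios has a subsequence that converges to a flow, $\cM_i \rightharpoonup \cM$. The supports then converge locally in the Hausdorff sense, and the convergence is smooth near $\reg \cM$. If also $X_i \to X$ and $\rho_i \to 0$, then every limit of the rescalings of $\cM_i$ about $X_i$ by $\rho_i$ has all its densities at most $\Theta_\cM(X)$, by the monotonicity formula.

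\begin{definition}
We write $X \in \singgen \cM$ if some tangent flow at $X$ is a shrinking $\SS^k \times \RR^{n-k}$, $1 \leq k \leq n$, with multiplicity one. The other singular points are called \emph{nongeneric}, and $\Tbad(\cM) \in (0,\infty]$ is the infimum of their times.
\end{definition}

At a point of $\singgen \cM$ the density is less than $2$, and the tangent flow is unique \cite{CM15}.

\subsection{The Jacobi operator}
On $\reg \cM$ let
\[ \cL := \partial_t - \Delta - |A|^2, \]
where $\partial_t$ is taken along normal trajectories. Then $\cL H = 0$, and $\cL$ annihilates the normal variation of any smooth family of flows. The normal graph of a small function $v$ solves \eqref{eq:mcf} if and only if
\begin{equation} \label{eq:graph}
\cL v = Q(v).
\end{equation}
Here $Q(v)$ is a smooth function of $A$, $\nabla A$, and $(v, \nabla v, \nabla^2 v)$. It vanishes to second order at $(v,\nabla v,\nabla^2 v) = 0$, and it scales like a curvature.

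\subsection{Level set flow} \label{subsec:lsf}
For the facts below see \cite{ES, CGG, Giga}. Continuous initial data that are constant outside a compact set determine a unique continuous viscosity solution $u$ of \eqref{eq:lse}. It depends continuously on the data in the uniform norm, and it is Lipschitz in $(\bx,t)$ if the data are smooth. We only consider levels $s$ below the value at infinity, which can be arranged by changing the sign of $u$. The spacetime sets $\{u<s\}$ and $\{u>s\}$ depend only on their initial slices, and $\{u \leq s\}$ is compact.

Call a closed set $\cK \subset \RR^{n+1} \times [0,\infty)$ a \emph{subsolution} if its indicator function is a viscosity subsolution of \eqref{eq:lse} for $t>0$. This is a local condition. It holds for $\{u \leq s\}$ and $\{u \geq s\}$, and for smooth regions whose outward normal velocity is at most $-H$. Suppose that $\cK$ is a subsolution and that $\cK$ or its complement is bounded. The comparison principle gives
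\begin{equation} \label{eq:comparison}
\cK \cap \{t=0\} \subset \{u<s\} \implies \cK \subset \{u<s\},
\end{equation}
and likewise with $\{u>s\}$ in place of $\{u<s\}$.

\section{Technical ingredients} \label{sec:ingredients}

\subsection{Mean convex neighborhoods}
We need the results of Bamler--Lai in the following form. The sequence $\cM_i$ is allowed to be constant.

\begin{theorem}[\cite{BL}] \label{theo:BL}
Let $\cM_i \rightharpoonup \cM$ be flows in $\RR^{n+1}$ and let $X \in \singgen \cM$.
\begin{enumerate}
\item[(a)] There are a neighborhood $B \times I$ of $X$, with $B$ a ball and $I$ an open interval, and a compact $I' \subset I$ such that the following holds for large $i$. In $B \times I$, all singular points of $\cM_i$ are generic, $H \neq 0$ at all regular points, and $\supp \cM_i$ is the graph of a continuous function $B \to I'$.
\item[(b)] If $X_i \in \reg \cM_i$ and $X_i \to X$, then $|H(X_i)| \to \infty$. Along a subsequence, the rescalings of $\cM_i$ about $X_i$ by $|H(X_i)|^{-1}$ converge smoothly, with multiplicity one, on compact subsets of $\RR^{n+1} \times (-\infty,0]$. The limit is an ancient flow of complete convex hypersurfaces with $H>0$ and $\sup_{t \leq 0} H < \infty$.
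\end{enumerate}
\end{theorem}

\begin{proof}
For every $\delta>0$ and all large $i$, the flow $\cM_i$ has a $\delta$-neck, in the sense of \cite{BL}, centered at the position of $X$ at a slightly earlier time. So \cite[Theorem 1.15]{BL} applies with any accuracy. It gives (a). It also shows that the rescalings in (b) are $\eps_i$-close, on backward neighborhoods of size $\eps_i^{-1}$, to ancient asymptotically cylindrical flows $\cN_i$, where $\eps_i \to 0$.

The $\cN_i$ are convex and noncollapsed \cite[Theorem 1.2]{BL}. Their inscribed radius is therefore at least $1/H$ \cite{HK}, so they survive until a definite positive time. By \cite[Theorem 1.10]{BL}, a subsequence converges smoothly for $t \leq 0$ to a flow of the same kind. That flow has bounded curvature for $t \leq 0$ by \cite[Theorem 1.3]{BL}. If $|H(X_i)|$ were bounded along a subsequence, $\cM$ would thus have bounded curvature in a backward neighborhood of $X$, which is false.
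\end{proof}

\subsection{Uniqueness before the first nongeneric time}
The next statement combines \cite{HW} with \cite{CHH}, \cite[Corollary 1.16]{BL}, and \cite[Appendix G]{CCMS1}. See also \cite[Remark 1]{CCMS2}.

\begin{theorem} \label{theo:unique}
Let $\cM$ be a flow of $M = \partial K$, and let $u$ solve \eqref{eq:lse} with $u(\cdot,0)$ negative in $\Int K$ and positive outside $K$. For $t<\Tbad(\cM)$, every flow of $M$ agrees with $\cM$, and
\[ \supp \cM = \{u=0\} = \partial\{u<0\} = \partial\{u>0\}, \]
where boundaries are taken in spacetime.
\end{theorem}

In particular, $u$ changes sign across $\reg \cM$ at these times. We let $\nu$ point into $\{u>0\}$. By Theorems \ref{theo:BL}(a) and \ref{theo:unique}, if $M_i \to M$ smoothly and $M$ is generic, then the flows converge and $M_i$ is generic for large $i$.

\subsection{Nongeneric points in $\RR^3$ have genus}

\begin{theorem}[\cite{Ilmanen95, BK23, Brendle}] \label{theo:genus}
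Let $\cM$ be a flow of a closed embedded surface $M \subset \RR^3$. If $\Tbad(\cM)<\infty$, then there is a nongeneric point at time $\Tbad(\cM)$. Let $X$ be a nongeneric point, and assume that
\begin{enumerate}
\item[(a)] $\ft(X) = \Tbad(\cM)$, or
\item[(b)] $\cM$ is a limit of flows of generic surfaces that converge smoothly to $M$.
\end{enumerate}
Then every tangent flow at $X$ is given, for $t<0$, by a smooth properly embedded shrinker with multiplicity one and positive genus.
\end{theorem}

\begin{proof}
For the first assertion, and for smoothness and multiplicity one in case (a), see \cite[Section 3]{CCMS2}. In case (b), $\cM$ is almost regular by \cite[Theorems 1.1 and 1.7]{BK23}, so \cite[Theorem 1.2 and Lemma 2.13]{BK23} apply. The shrinker is not a plane, by unit-regularity. It is not a sphere or a cylinder, so it has positive genus by \cite{Brendle}.
\end{proof}

\subsection{Loops in the complement}
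All homology has rational coefficients.

\begin{theorem}[\cite{White95}] \label{theo:white}
Let $W \subset \RR^3 \times [0,T]$ be the complement of the level set flow of a closed surface. Then $H_1(W \cap \{t=0\}) \to H_1(W)$ is surjective.
\end{theorem}

We combine this with a standard property of linking numbers. Let $C, C'$ be disjoint $2$-chains in $\RR^3 \times [0,T]$ with $\partial C = \gamma_T - \gamma_0$ and $\partial C' = \gamma_T' - \gamma_0'$, where $\gamma_t, \gamma_t'$ are cycles in $\RR^3 \times \{t\}$. Then
\begin{equation} \label{eq:linking}
\lk(\gamma_0,\gamma_0') = \lk(\gamma_T,\gamma_T'),
\end{equation}
because the difference of the two sides is, up to sign, the intersection number of $C$ and $C'$.

\section{Barriers} \label{sec:barriers}

Let $M_a = \partial K_a \subset \RR^{n+1}$ be a smooth family with $M_0$ generic. Let $u^a$ solve \eqref{eq:lse} with initial data the signed distance to $M_a$, truncated above at $1$. We restrict $a$ to a closed ball $\cA$ about $0$, which we will shrink finitely many times. We may assume that every $M_a$ is generic, with flow $\cM_a$. Fix $t_*>0$ such that these flows are smooth on $[0,2t_*]$. On that interval they depend smoothly on $a$, by classical theory.

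\begin{proposition} \label{prop:barrier}
After shrinking $\cA$, there are a constant $C$ and a smooth compactly supported vector field $Z$ on $\RR^{n+1} \times [0,\infty)$ with the following properties. Near $t=0$, the field $Z$ is tangent to the time slices, and along each $M_a$ it points strictly out of $K_a$. If $a \neq b$ lie in $\cA$ and $\tau = C|a-b|$, then the flow $\Phi$ of $Z$ satisfies
\begin{equation} \label{eq:barrier}
\Phi_{-\tau}(\{u^a \leq 0\}) \subset \{u^b<0\}, \qquad \Phi_{\tau}(\{u^a \geq 0\}) \subset \{u^b>0\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $X \in \sing \cM_0$, and let $B \times I$ be as in Theorem \ref{theo:BL}(a). The complement of $\supp \cM_0$ in $B \times I$ has two components, one later and one earlier. By Theorem \ref{theo:unique}, $u^0$ has opposite signs on them. Call $X$ positive or negative according to the sign on the later component. Since $u^a \to u^0$ uniformly, the same picture with the same signs holds for $a$ near $0$.

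The positive and the negative points form disjoint compact sets. They therefore have disjoint open neighborhoods $\cU^+, \cU^- \subset \{t>2t_*\}$ such that, after shrinking $\cA$, the following holds for all $a \in \cA$:
\begin{itemize}
\item locally in $\cU^+$, the time slices of $\{u^a \leq 0\}$ decrease and those of $\{u^a \geq 0\}$ increase, while in $\cU^-$ the reverse holds;
\item $\pm H>0$ on $\reg \cM_a \cap \cU^\pm$.
\end{itemize}
Choose an open set $\cV$ with $\sing \cM_0 \subset \cV \Subset \cU^+ \cup \cU^-$. Choose a cutoff function $\chi$ that is supported in $\cU^+ \cup \cU^-$ and equals $1$ near $\bar\cV$. Let $\tilde\nu$ be a smooth, compactly supported, spatial vector field that equals $\nu$ on $\supp \cM_0 \setminus \cV$. For a constant $\Lambda>0$, put
\[ Z := e^{\Lambda t} \big( \pm \chi \, \partial_t + (1-\chi) \tilde\nu \big), \]
with the sign $\pm$ on $\cU^\pm$. Here $\partial_t$ is the coordinate field of spacetime.

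Moving a flow in the spacetime direction $(\xi,\lambda)$ displaces its time slices with normal speed $\xi \cdot \nu + \lambda H$. Let $\psi_a$ be the speed that $Z$ induces on $\reg \cM_a$. Then $\psi_0 = e^{\Lambda t} f$ with $f = \chi |H| + 1 - \chi > 0$, and $\cL \psi_0 = e^{\Lambda t}(\Lambda f + \cL f)$. The set $\supp \cM_0 \setminus \cV$ is compact and regular, so we can fix $\Lambda$ such that $\cL \psi_0 \geq 2$ on it. After shrinking $\cA$, each $\supp \cM_a \setminus \cV$ is regular, with uniform bounds, and $\cL \psi_a \geq 1$ there.

\begin{claim}
There is $\tau_0>0$ such that $\cK := \Phi_{-\tau}(\{u^a \leq 0\})$ is a subsolution for all $a \in \cA$ and $0<\tau\leq\tau_0$.
\end{claim}

\begin{proof}[Proof of Claim]
It suffices to check this at the points $\Phi_{-\tau}(X)$ with $X \in \supp \cM_a$.

Suppose that $X \notin \cV$. Then $\partial \cK$ is locally the normal graph over $\cM_a$ of a function $-\tau\psi_a + O(\tau^2)$, where the error is controlled with derivatives. The sum of its normal velocity and its mean curvature is $-\tau \cL \psi_a + O(\tau^2) < 0$, as required.

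Suppose that $X \in \cV$. Locally, $\cK = \{(\bx,t) : u^a(\bx,\theta(t)) \leq 0\}$, where $\theta$ is the time-$\tau$ map of $\pm e^{\Lambda t}\partial_t$. Let a smooth function $\phi$ touch the indicator function of $\cK$ from above at $\Phi_{-\tau}(X)$. Since $\{u^a \leq 0\}$ is a subsolution, the required inequality holds with $\phi_t/\theta'$ in place of $\phi_t$. In $\cU^+$ we have $\theta' \geq 1$, and $\phi_t \leq 0$ because the slices decrease. In $\cU^-$ we have $\theta' \leq 1$ and $\phi_t \geq 0$. In both cases $\phi_t \leq \phi_t/\theta'$, which proves the claim.
\end{proof}

By symmetry, $\Phi_\tau(\{u^a \geq 0\})$ is also a subsolution. For small $\cA$, the field $Z$ is uniformly transverse to the $M_a$. Hence \eqref{eq:barrier} holds at $t=0$ for a suitable $C$. Shrink $\cA$ so that $C \operatorname{diam} \cA \leq \tau_0$, and apply \eqref{eq:comparison}.
\end{proof}

\begin{corollary} \label{coro:lipschitz}
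For $a,b \in \cA$, the Hausdorff distance between $\supp \cM_a$ and $\supp \cM_b$, in the Euclidean metric of spacetime, is at most $C'|a-b|$.
\end{corollary}

\begin{proof}
If $u^b(Y) = 0$, then \eqref{eq:barrier} gives $u^a(\Phi_{-\tau}(Y)) < 0 < u^a(\Phi_\tau(Y))$. So $u^a$ vanishes within distance $\tau \sup|Z|$ of $Y$. The roles of $a$ and $b$ can be exchanged.
\end{proof}

\section{Proof of Theorem \ref{theo:count}} \label{sec:count}

It suffices to consider $s \in (-s_0,s_0)$ for a fixed $s_0<1$. Let $u$ solve \eqref{eq:lse} with $u(\cdot,0)$ equal to $s$ on $M_s$ for $|s| \leq s_0$, to $-s_0$ on $K_{-s_0}$, and to $s_0$ outside $K_{s_0}$.

The inclusions among the sets $\Int K_s$ are homotopy equivalences, and so are the inclusions among the sets $\RR^3 \setminus K_s$. We use them to identify all the spaces $H_1(\Int K_s)$ with a single space $V^-$, and all the spaces $H_1(\RR^3 \setminus K_s)$ with a single space $V^+$. Both have dimension $g$, and the linking number defines a pairing between them. Set
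\[ E^-(s) := \ker\big(V^- \to H_1(\{u<s\})\big), \qquad E^+(s) := \ker\big(V^+ \to H_1(\{u>s\})\big). \]
The spaces $E^-(s)$ increase with $s$, and $\iota(M_s) = \dim E^-(s)$. So $\iota(M_s)$ is nondecreasing. Since $\{u<s\}$ and $\{u>s\}$ are disjoint, \eqref{eq:linking} with $\gamma_T = \gamma_T' = 0$ gives
\[ \lk(\alpha,\beta) = 0 \quad \text{for all } \alpha \in E^-(s), \ \beta \in E^+(s). \]
Suppose now that $s_-<s_+$, that $\alpha_1, \ldots, \alpha_m \in E^-(s_+)$ and $\beta_1, \ldots, \beta_m \in E^+(s_-)$, and that the matrix $\lk(\alpha_i,\beta_j)$ is invertible. Then the $\alpha_i$ are linearly independent modulo $E^-(s_-)$, so
\begin{equation} \label{eq:jump}
\iota(M_{s_+}) - \iota(M_{s_-}) \geq m.
\end{equation}
The next lemma produces such classes.

\begin{lemma} \label{lemm:cycles}
Let $s_-<\sigma<s_+$, let $\cM$ be a flow of $M_\sigma$, and let $0<T<\Tbad(\cM)$. Let $S$ be a compact surface with boundary, of genus at least $m$, in the time-$T$ slice of $\reg \cM$. Assume that $S$ lies in a finite disjoint union $U$ of open balls, and that $s_-<u(\cdot,T)<s_+$ on $U$. Then there are $\alpha_1, \ldots, \alpha_m \in E^-(s_+)$ and $\beta_1, \ldots, \beta_m \in E^+(s_-)$ with $\lk(\alpha_i,\beta_j) = \delta_{ij}$. Moreover,
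\begin{enumerate}
\item[(a)] each $\alpha_i$ bounds in $\{u<s_+, \ t \leq T\}$, and
\item[(b)] each $\beta_j$ is homologous in $\{u>\sigma, \ t \leq T\}$ to a cycle at time $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{theo:unique}, a cycle $\gamma$ in $S$ has small normal push-offs $\gamma^- \subset U \cap \{u(\cdot,T)<\sigma\}$ and $\gamma^+ \subset U \cap \{u(\cdot,T)>\sigma\}$. Consider the Seifert form $\ell(\gamma,\eta) := \lk(\gamma^-,\eta^+)$ on $H_1(S)$. Up to sign, $\ell(\gamma,\eta) - \ell(\eta,\gamma)$ is the intersection form of $S$, which has rank at least $2m$. So $\ell$ has rank at least $m$, and there are cycles $\gamma_i, \eta_j$ with $\ell(\gamma_i,\eta_j) = \delta_{ij}$.

By Theorem \ref{theo:white}, $\gamma_i^-$ is homologous in $\{u<\sigma, \ t \leq T\}$ to a cycle $\alpha_i$ at time $0$. Likewise, $\eta_j^+$ is homologous in $\{u>\sigma, \ t \leq T\}$ to a cycle $\beta_j$ at time $0$. This gives (b), and $\lk(\alpha_i,\beta_j) = \delta_{ij}$ by \eqref{eq:linking}. Since $H_1(U) = 0$, the cycles $\gamma_i^-$ and $\eta_j^+$ bound in $U \times \{T\} \subset \{s_-<u<s_+\}$. This gives (a), and it shows that $\beta_j \in E^+(s_-)$.
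\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:count}(a)]
Suppose that $M_s$ is nongeneric, and let $\cM$ be a flow of $M_s$. By Theorem \ref{theo:genus}, there is a point $(\bx_0,t_0)$ with $t_0 = \Tbad(\cM)$ at which the tangent flows are smooth, with multiplicity one and positive genus. So there are $R<\infty$ and $\rho_i \to 0$ such that the time-$(t_0-\rho_i^2)$ slice of $\reg \cM$ contains a compact surface of positive genus inside $B_{R\rho_i}(\bx_0)$. Let $\eps>0$ be small. Since $u$ is continuous and $u(\bx_0,t_0) = s$, Lemma \ref{lemm:cycles} applies for large $i$, with $\sigma = s$ and $s_\pm = s \pm \eps$. By \eqref{eq:jump}, $\iota(M_{s+\eps}) > \iota(M_{s-\eps})$. Hence $\iota$ is not constant near $s$.

Suppose instead that $M_s$ is generic. Let $s_-<s<s_+$ be close to $s$. Proposition \ref{prop:barrier} gives $\tau>0$ with $\Phi_{-\tau}(\{u \leq s_+\}) \subset \{u<s_-\}$. Represent a class in $E^-(s_+)$ by a cycle $\alpha$ in $\Int K_{s_-}$. Then $\Phi_{-\tau}(\alpha)$ bounds in $\{u<s_-\}$. It is homotopic to $\alpha$ in $\Int K_{s_-}$, because $Z$ points out of $K_{s_-}$. So $E^-(s_+) = E^-(s_-)$, and $\iota$ is constant near $s$.
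\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:count}(b)]
The jumps of $\iota(M_s)$ add up to at most $g$. So it suffices to fix $s$, a small $\eps>0$, finitely many nongeneric points $X$ of $\cM_s$, and integers $1 \leq m_X \leq \genus(X)$, and to show that
\begin{equation} \label{eq:total}
\iota(M_{s+\eps}) - \iota(M_{s-\eps}) \geq \sum_X m_X.
\end{equation}

Let $t_1 > \cdots > t_p$ be the times of the chosen points. Put $t_{p+1} = 0$ and $\sigma_0 = s+\eps$. For $k = 1, \ldots, p$ in turn, we choose $T_k \in (t_{k+1},t_k)$ and $\sigma_k \in (s,\sigma_{k-1})$ as follows. Take tangent flows along a common sequence of scales at all the chosen points of time $t_k$, and apply Theorem \ref{theo:genus}(b). This gives a time $T_k$ at which $\reg \cM_s$ contains a compact surface of genus at least $\sum_{\ft(X) = t_k} m_X$, lying in disjoint balls on which
\[ s-\eps < u(\cdot,T_k) < \sigma_{k-1}. \]
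The flows that approximate $\cM_s$ converge smoothly near this surface. So we can choose $\sigma_k$ such that $M_{\sigma_k}$ is generic and its flow contains such a surface as well.

Apply Lemma \ref{lemm:cycles} with $(s_-,\sigma,s_+,T) = (s-\eps,\sigma_k,\sigma_{k-1},T_k)$. We obtain classes $\alpha^k_i \in E^-(s+\eps)$ and $\beta^k_j \in E^+(s-\eps)$ with $\lk(\alpha_i^k,\beta_j^k) = \delta_{ij}$.

If $k>l$, then $\alpha_i^k$ bounds in $\{u<\sigma_l, \ t \leq T_l\}$, while $\beta_j^l$ is homologous in $\{u>\sigma_l, \ t \leq T_l\}$ to a cycle at time $T_l$. By \eqref{eq:linking}, $\lk(\alpha_i^k,\beta_j^l) = 0$. The full linking matrix is therefore block triangular with identity blocks on the diagonal. Now \eqref{eq:total} follows from \eqref{eq:jump}.
\end{proof}

\begin{corollary} \label{coro:walls}
Let $M \subset \RR^3$ be a closed embedded surface of genus $g$, and let $M[\psi]$ be the normal graph of $\psi \in C^\infty(M)$. There are $\eps>0$ and functions $\sigma_1 \leq \cdots \leq \sigma_g$ on $\{\|\psi\|_{C^0}<\eps\}$, which are $1$-Lipschitz in the $C^0$ norm, such that for $|s|<\eps$,
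\[ M[\psi+s] \text{ is nongeneric} \iff s \in \{\sigma_1(\psi), \ldots, \sigma_g(\psi)\}. \]
\end{corollary}

\begin{proof}
Take $2\eps$ smaller than the normal injectivity radius of $M$. Let $\sigma_j(\psi)$ be the infimum of the $s \in (-\eps,\eps)$ with $\iota(M[\psi+s]) \geq j$, or $\eps$ if there is no such $s$. The equivalence is Theorem \ref{theo:count}(a). The Lipschitz bound holds because $\psi<\psi'$ implies $\iota(M[\psi]) \leq \iota(M[\psi'])$.
\end{proof}

\section{Proof of Theorem \ref{theo:smooth}} \label{sec:smooth}

We return to the setting of Section \ref{sec:barriers}. Constants may depend on the family, but not on the parameters in $\cA$ or on the point of the flow. With $r$ as in \eqref{eq:scale}, put
\[ \cR_a(\rho) := \{X \in \reg \cM_a : r(X)>\rho\}. \]
For a function $f$ on part of $\reg \cM_a$ and a number $\eta>0$, the notation $f = O(\eta r^p)$ will mean that $|\nabla^j \partial_t^l f| \leq C_{j,l} \, \eta \, r^{p-j-2l}$ for all $j,l \geq 0$.

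\begin{lemma} \label{lemm:local}
There is $c_0 \in (0,\sqrt{t_*})$ such that the following holds for $a \in \cA$ and $X \in \reg \cM_a$. In $P(X,c_0r(X))$, the flow $\cM_a$ is regular and $\frac12 r(X) \leq r \leq 2r(X)$. After rescaling about $X$ by $r(X)$, this part of the flow is a single graph over the tangent plane at $X$, with uniform bounds on all derivatives.
\end{lemma}

\begin{proof}
By a contradiction argument and interior estimates, it suffices to consider a sequence $(a_i,X_i) \to (a,X)$ and to show that a subsequence of the rescaled flows converges smoothly, with multiplicity one, near the origin. This is clear if $X \in \reg \cM_a$. Otherwise Theorem \ref{theo:BL}(b) applies. The Brakke limit then has density one at the origin, so it is regular in a full parabolic neighborhood, and the convergence is smooth there.
\end{proof}

\subsection{The weighted estimate}

\begin{lemma} \label{lemm:liouville}
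Let $\cN$ be an ancient flow as in Theorem \ref{theo:BL}(b), and let $N>1$. If $w$ is a weak solution of $\cL w \leq 0$ on $\cN \cap \{t<0\}$ with $0 \leq w \leq 2H^N$, then $w = 0$ almost everywhere.
\end{lemma}

\begin{proof}
Since $H$ is bounded, $m := \operatorname{ess\,sup} w/H$ is finite. Suppose that $m>0$. Choose points $Y_j$ such that $w/H>m-1/j$ on a set of positive measure in every backward parabolic neighborhood of $Y_j$. Then $2H(Y_j)^{N-1} \geq m-1/j$.

By convexity $|A| \leq H$, so $A$ and all its derivatives are bounded. A subsequence of the flows pointed at $Y_j$ therefore converges smoothly to a complete connected ancient flow $\cN'$, defined for $t \leq 0$. It has bounded curvature, and $H>0$ at its base point.

The function $z := mH-w$ is a nonnegative supersolution of $\cL$. Its essential infimum over each backward neighborhood of $Y_j$ is at most $j^{-1}\sup H$. By the weak Harnack inequality \cite[Chapter VI]{Lieberman}, the translates of $z$ tend to zero in $L^1_{\textnormal{loc}}$ on $\cN' \cap \{t<0\}$. Since $z \geq mH-2H^N$, we get $mH \leq 2H^N$ on $\cN'$. So at each point of $\cN'$, either $H=0$ or $H \geq \kappa := (m/2)^{1/(N-1)}$. By connectedness, $H \geq \kappa$ everywhere. Hence
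\[ (\partial_t - \Delta) H = |A|^2 H \geq \kappa^3/n. \]
By the maximum principle, $H(\cdot,0) \geq \kappa^3|t|/n$ for every $t<0$. This is absurd.
\end{proof}

\begin{proposition} \label{prop:weighted}
For every $N>1$ there is $K<\infty$ with the following property. Let $a \in \cA$, $\rho,\eta>0$, and $T \in (0,\infty]$. Let $w \geq 0$ be bounded and locally Lipschitz on $\cR_a(\rho) \cap \{t<T\}$. Assume that
\begin{enumerate}
\item[(a)] $\cL w \leq \eta \, r^{-N-2}$ weakly, and
\item[(b)] $w \leq \eta \, r^{-N}$ wherever $r \leq K\rho$ or $t \leq t_*$.
\end{enumerate}
Then $w \leq K\eta \, r^{-N}$ on all of $\cR_a(\rho) \cap \{t<T\}$.
\end{proposition}

The point is that $N$ can be arbitrarily large, while $K$ does not depend on $\rho$.

\begin{proof}
We claim that there is an integer $i$ such that, whenever the assumptions hold with $K=i$,
\[ \sup e^{-it} r^N w \leq i\eta. \]
The flows are all extinct by some time $T_0$, so the proposition then holds with $K = ie^{iT_0}$.

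Suppose that the claim fails for every $i \geq 2$, with data $a_i, \rho_i, \eta_i, T_i, w_i$. Choose $X_i$ at which $e^{-it}r^Nw_i$ is at least half its supremum, and put $r_i := r(X_i)$. Then $r_i^Nw_i(X_i) > i\eta_i/2$. By (b),
\begin{equation} \label{eq:weighted-1}
r_i > i\rho_i, \qquad \ft(X_i)>t_*.
\end{equation}
Rescale about $X_i$ by $r_i$, and set $\hat w_i := w_i/w_i(X_i)$. For rescaled times $t \leq 0$ we have
\begin{equation} \label{eq:weighted-2}
\hat w_i \leq 2(r_i/r)^N e^{ir_i^2t}, \qquad \cL \hat w_i \leq \tfrac2i (r_i/r)^{N+2}.
\end{equation}
By Lemma \ref{lemm:local} and \eqref{eq:weighted-1}, $\hat w_i$ is defined on the backward parabolic ball of radius $c_0$ about the origin. On this ball the geometry is uniformly controlled and $r_i/r \leq 2$. Since $\hat w_i = 1$ at the origin, the mean value inequality for subsolutions gives, for large $i$,
\begin{equation} \label{eq:weighted-3}
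\int_{-c_0^2}^0 \int_{B_{c_0}} \hat w_i \geq c > 0.
\end{equation}
Comparing \eqref{eq:weighted-3} with \eqref{eq:weighted-2}, we see that $ir_i^2$ is bounded. So $r_i \to 0$.

Along a subsequence, $a_i \to a$ and $X_i$ converges to a point, which must lie in $\sing \cM_a$. By Theorem \ref{theo:BL}(b), we may assume that the rescaled flows converge to an ancient flow $\cN$, and then $r_i/r \to H$ locally uniformly. By \eqref{eq:weighted-1}, the domains of the $\hat w_i$ exhaust $\cN$. By \eqref{eq:weighted-2} and the energy inequality, a subsequence of the $\hat w_i$ converges weakly to a function $w$ with $\cL w \leq 0$ and $0 \leq w \leq 2H^N$. By \eqref{eq:weighted-3}, $w \neq 0$. This contradicts Lemma \ref{lemm:liouville}.
\end{proof}

\subsection{Nearby flows as graphs}

\begin{lemma} \label{lemm:graph}
There are $K_0<\infty$ and $c_1>0$ with the following property. If $a,b \in \cA$ and $|a-b| \leq \delta$, then there is a smooth function $v_b$ on $\cR_a(K_0\sqrt\delta)$ whose normal graph lies in $\reg \cM_b$ and contains $\supp \cM_b \cap P(X,c_1r(X))$ for every $X \in \cR_a(2K_0\sqrt\delta)$. It satisfies
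\begin{equation} \label{eq:first-order}
v_b = O(\delta r^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
For $t \leq 2t_*$ this is classical. Consider sequences with $|a_i-b_i| \leq \delta_i$, $X_i \in \reg \cM_{a_i}$, $\ft(X_i) \geq t_*$, and $\delta_i/r_i^2 \to 0$, where $r_i = r(X_i)$. Rescale $\cM_{a_i}$ and $\cM_{b_i}$ about $X_i$ by $r_i$, and pass to limits $\cN$ and $\cN'$. By Lemma \ref{lemm:local}, $\cN$ is a smooth graph in $P := P((\bOh,0),c_0)$. We claim that $\cN' = \cN$ in $P$.

Along a subsequence, $a_i$ and $b_i$ have a common limit $a$. If $r_i \not\to 0$, the claim follows because $\cM_{a_i}$ and $\cM_{b_i}$ both converge to $\cM_a$. If $r_i \to 0$, then $X_i$ subconverges to a point of $\singgen \cM_a$, so all densities of $\cN'$ are less than $2$. By Corollary \ref{coro:lipschitz}, $\cN$ and $\cN'$ have the same support. Every tangent flow of $\cN'$ in $P$ is therefore a plane with integer multiplicity less than $2$. The claim follows from unit-regularity.

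Thus both sequences converge smoothly in $P$ to the same limit. It follows that if $\delta/r(X)^2$ is small enough, then in $P(X,c_0r(X)/2)$ the flow $\cM_b$ is the normal graph of a function $v_b$ over $\cM_a$. After rescaling, $v_b$ is as small as we like in $C^2$, and by interior estimates all its derivatives are bounded. These local functions agree on overlaps.

Near $X$, the flow $\cM_a$ has speed at most $2/r(X)$. So Corollary \ref{coro:lipschitz} gives $|v_b| \leq C\delta/r$. Finally, regard \eqref{eq:graph} as a linear homogeneous parabolic equation for $v_b$ with controlled coefficients. Interior estimates give \eqref{eq:first-order}.
\end{proof}

\subsection{Approximation by polynomials in the parameter}

Fix a closed ball $D = \{|b-a| \leq \delta\} \subset \cA$. For $k \geq 1$, choose finitely many points of the unit ball of $\RR^d$ at which a polynomial of degree less than $k$ can be uniquely interpolated. For $k=1$ choose the center. Transplant these points to $D$, and let $\Pi_k$ be the resulting interpolation operator in the variable $b$. It fixes polynomials of degree less than $k$, it commutes with $\cL$, and it is bounded in the uniform norm independently of $D$. Note that $\Pi_1 v = v_a = 0$.

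\begin{proposition} \label{prop:polynomial}
For every $k \geq 1$ we have
\begin{equation} \label{eq:polynomial}
v - \Pi_k v = O(\delta^k r^{1-2k}) \quad \text{on } \cR_a(4^kK_0\sqrt\delta),
\end{equation}
uniformly in $b \in D$, with constants that do not depend on $D$.
\end{proposition}

\begin{proof}
For $t \leq 2t_*$ this follows from Taylor's theorem. For $k=1$ it is \eqref{eq:first-order}. Assume that it holds up to some $k \geq 1$, and put $\rho := 4^kK_0\sqrt\delta$. On $\cR_a(\rho)$ we can write
\[ v = p_1 + \cdots + p_{k-1} + O(\delta^kr^{1-2k}), \qquad p_l := (\Pi_{l+1}-\Pi_l)v = O(\delta^lr^{1-2l}). \]
Each $p_l$ is a polynomial in $b$ of degree at most $l$.

Near a given point, rescale so that $r=1$, and let $\eps$ be the value of $\delta/r^2$ at that point. Then $v$ has size $\eps$, $p_l$ has size $\eps^l$, and the remainder has size $\eps^k$. Replace $Q$ by its Taylor polynomial of degree $k$, at the cost of an error of size $\eps^{k+1}$, and expand multilinearly. Every term has at least two factors. So a term that involves the remainder has size $\eps^{k+1}$. A term in $p_{l_1}, \ldots, p_{l_m}$ has size $\eps^{k+1}$ if $l_1+\cdots+l_m>k$, and is otherwise a polynomial in $b$ of degree at most $k$. The same bounds hold for derivatives.

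The operator $1-\Pi_{k+1}$ annihilates these polynomials. Hence, by \eqref{eq:graph}, the function $w := v-\Pi_{k+1}v$ satisfies
\[ \cL w = (1-\Pi_{k+1})Q(v) = O(\delta^{k+1}r^{-2k-3}) \quad \text{on } \cR_a(\rho). \]
We apply Proposition \ref{prop:weighted} to $|w|$, with $N = 2k+1$ and $\eta = C\delta^{k+1}$. Assumption (a) holds because $\cL|w| \leq |\cL w|$ weakly. Assumption (b) holds for $t \leq t_*$ by the first sentence of this proof. Where $r \leq K\rho$, it holds because \eqref{eq:first-order} gives
\[ r^N|w| \leq C\delta r^{2k} \leq C(4^kKK_0)^{2k} \, \delta^{k+1}. \]
We conclude that $|w| \leq C\delta^{k+1}r^{-2k-1}$ on $\cR_a(\rho)$. Lemma \ref{lemm:local} and interior estimates give the corresponding bounds for all derivatives on $\cR_a(4\rho)$. This is \eqref{eq:polynomial} for $k+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:smooth}]
Let $a_0$ be close to $0$ and let $X \in \reg \cM_{a_0}$. Rescale spacetime about $X$ by $r(X)$, and measure the parameter in units of $r(X)^2$. The estimates \eqref{eq:first-order} and \eqref{eq:polynomial} are invariant under this change, and \eqref{eq:smooth} becomes the statement that all derivatives of $h$ are bounded.

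By Lemmas \ref{lemm:local} and \ref{lemm:graph}, for $b$ in a ball of definite size about $a_0$, the flow $\cM_b$ is the graph of a function $h(\cdot,\cdot,b)$ in a parabolic ball of definite size. The derivatives of $h$ in $(\by,t)$ are bounded and are continuous in $b$. On these graphs, $r$ is comparable to $r(X)$.

Fix $k$. Let $a$ be another parameter in this ball, and let $\delta$ be small depending on $k$. By Proposition \ref{prop:polynomial}, for $|b-a| \leq \delta$ the flow $\cM_b$ is locally the normal graph over $\cM_a$ of $p+O(\delta^k)$, where $p = p_1+\cdots+p_{k-1}$. The polynomial $p_l$ has degree at most $l$ and has size $\delta^l$ on a ball of radius $\delta$. So all derivatives of $p$, including those in $b$, are bounded independently of $\delta$.

By the implicit function theorem, the normal graph of $p$ is the graph over our fixed plane of a function $\tilde h(\by,t,b)$. All derivatives of $\tilde h$ are bounded, and $h-\tilde h$ has size $\delta^k$ together with its derivatives in $(\by,t)$. Let $F = \partial_\by^j\partial_t^l h$, and take $|e| = \delta/k$. It follows that
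\[ \Big| \sum_{i=0}^k (-1)^i \binom ki F(\by,t,a+ie) \Big| \leq C|e|^k, \]
uniformly in $a$. Letting $e \to 0$, we find that the $k$-th derivative of $F$ in any direction of the parameter is bounded in the sense of distributions. By polarization, so is $\partial_b^kF$. Since $j$, $k$, $l$ were arbitrary, $h$ is smooth and satisfies \eqref{eq:smooth}.
\end{proof}

\section{Proof of Theorem \ref{theo:levelset}} \label{sec:levelset}

We may assume that $s=0$. We apply the results of Sections \ref{sec:barriers} and \ref{sec:smooth} to the family $M_\sigma := \{u(\cdot,0)=\sigma\}$. For small $\sigma$ we have $\supp \cM_\sigma = \{u=\sigma\}$. We work in $\{|u|<\eps\}$, and let $\cZ$ be the union of the sets $\sing \cM_\sigma$. This is a relatively closed set, and $r$ is defined on its complement.

\subsection{Regular points}
Let $X \notin \cZ$, and let $h$ be given by Theorem \ref{theo:smooth}. In coordinates adapted to the tangent plane at $X$,
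\[ u\big(\by,h(\by,t,\sigma),t\big) = \sigma. \]
Since $u$ is Lipschitz, $\partial_\sigma h \neq 0$. By the inverse function theorem, $u$ is smooth off $\cZ$, and $|\nabla u| = |\partial_\sigma h|^{-1}\sqrt{1+|\partial_\by h|^2}$. So $|\nabla u| \geq r/C$ by \eqref{eq:smooth}. On the other hand, $(1+|H|)|\nabla u| = |\nabla u|+|u_t|$ is bounded. Thus
\begin{equation} \label{eq:gradient}
C^{-1}r \leq |\nabla u| \leq Cr \quad \text{off } \cZ.
\end{equation}
In particular, $|\partial_\sigma h|$ is comparable to $1/r(X)$. Apply the inverse function theorem again, after rescaling as in the proof of Theorem \ref{theo:smooth}. For a uniform $c_2>0$ and all $X \notin \cZ$, we obtain
\begin{equation} \label{eq:hessian}
P(X,c_2r(X)) \cap \cZ = \emptyset, \qquad |\nabla^2u(X)| \leq C.
\end{equation}

Let $X_0 \in \cZ$. Its tangent flow is a sphere or a cylinder. So for each small $\rho$, there is a regular point within parabolic distance $C\rho$ of $X_0$ at which $r \geq \rho/C$. By \eqref{eq:hessian}, $X_0$ is not a point of density of $\cZ$ with respect to parabolic balls. Hence $\cZ$ has Lebesgue measure zero.

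By \eqref{eq:gradient} and \eqref{eq:hessian}, $|\nabla u|$ is at most a constant times the parabolic distance to $\cZ$. So $\nabla u$ extends continuously by zero across $\cZ$. Since $u$ is Lipschitz and $\cZ$ is null, the extension is the gradient of $u$. It is locally Lipschitz in $\bx$: on a segment that misses $\cZ$ we integrate the Hessian bound, and on a segment that meets $\cZ$ we use the bound by the distance. This proves (b). It also proves (a), except for the continuity of $u_t$.

\subsection{Singular points}
Translate a given point of $\cZ$ to $(\bOh,0)$, and subtract a constant so that $u(\bOh,0)=0$. After changing the sign of $u$ if necessary, the proof of Proposition \ref{prop:barrier} and Theorem \ref{theo:BL}(b) show that $H \geq 1$ at all nearby regular points, for $\nu = \nabla u/|\nabla u|$. The function $\varphi := 1/|\nabla u|$ is the normal variation of the family $\cM_\sigma$, so $\cL\varphi = 0$. By \eqref{eq:gradient}, the quotient
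\[ q := \varphi/H = 1/u_t \]
satisfies $C_0^{-1} \leq q \leq C_0$ near $(\bOh,0)$, for some $C_0$.

\begin{claim} \label{clai:limit}
The function $q(X)$ has a limit as $X \to (\bOh,0)$, $X \notin \cZ$.
\end{claim}

\begin{proof}[Proof of Claim]
On each leaf, $(\partial_t-\Delta)q = 2\nabla\log H \cdot \nabla q$. Every blow-up limit of $q|_{\cM_0}$ at the origin is therefore a bounded ancient solution of the heat equation on a shrinking $\SS^k \times \RR^{n-k}$. Such a solution is constant. To see this, expand it in spherical harmonics. The coefficient of a harmonic with eigenvalue $\lambda$ on the unit sphere is $(-t)^{\lambda/2k}$ times a solution of the heat equation on $\RR^{n-k}$. If $\lambda>0$, that solution tends to zero uniformly as $t \to -\infty$, so it vanishes. If $\lambda=0$, it is constant by Liouville's theorem.

Fix $R \geq 1$. By the previous paragraph, for small $\rho$ there is $q_\rho \in [C_0^{-1},C_0]$ such that
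\begin{equation} \label{eq:limit-1}
|q-q_\rho| < R^{-1} \quad \text{on } \supp \cM_\sigma \cap \big(\bar B_{R\rho} \times \{-\rho^2\}\big)
\end{equation}
for $\sigma=0$. Fix such a $\rho$. Since $u$ is smooth off $\cZ$, \eqref{eq:limit-1} persists for all sufficiently small $\sigma$.

Put $\Omega := \bar B_{R\rho} \times [-\rho^2,\rho^2)$. If $\rho$ and then $\sigma$ are small, every point of $\supp \cM_\sigma \cap \Omega$ lies within parabolic distance $C(n)\rho$ of a regular point of $\cM_\sigma$ at time $-\rho^2$ with $H \geq 1/(2\rho)$. This is because the same holds, with room to spare, on the tangent flow. Lemma \ref{lemm:local} then gives a constant $C_1$, independent of $R$ and $\rho$, such that
\begin{equation} \label{eq:limit-2}
H \geq (C_1\rho)^{-1}, \qquad 4|\nabla H| \leq C_1|A|^2 \qquad \text{on } \reg \cM_\sigma \cap \Omega.
\end{equation}

Let $\zeta := (R\rho)^{-2}\big(|\bx|^2+2n(t+\rho^2)\big)$. Then $(\partial_t-\Delta)\zeta = 0$ along the flow, and $|\nabla\zeta| \leq 2/(R\rho)$ in $\Omega$. By \eqref{eq:limit-2},
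\[ \cL\Big(\zeta H - \frac{C_1}{R\rho}\Big) = -2\nabla\zeta\cdot\nabla H + \frac{C_1}{R\rho}|A|^2 \geq 0. \]
For either choice of sign, the function
\[ z := \pm(\varphi-q_\rho H) - \frac{1+C_0C_1^2}{R} \, H - C_0\Big(\zeta H-\frac{C_1}{R\rho}\Big) \]
therefore satisfies $\cL z \leq 0$ on $\reg \cM_\sigma \cap \Omega$. By \eqref{eq:limit-2} again,
\[ z \leq \big(|q-q_\rho| - R^{-1} - C_0\zeta\big)H. \]
So $z \leq C_0/r$. Moreover, $z<0$ where $t=-\rho^2$, by \eqref{eq:limit-1}, and where $|\bx|=R\rho$, because $\zeta \geq 1$ there.

Let $w$ equal $\max\{z,0\}$ in $\Omega$ and zero elsewhere. Then $\cL w \leq 0$ weakly on $\reg \cM_\sigma \cap \{t<\rho^2\}$, and $w$ vanishes on the initial smooth time interval. Apply Proposition \ref{prop:weighted} on $\cR_\sigma(\rho')$, with $N=2$ and $\eta = C_0K\rho'$. Letting $\rho' \to 0$ gives $w=0$. Hence
\[ |q-q_\rho| \leq \frac{1+C_0C_1^2}{R} + C_0\zeta \quad \text{on } \reg \cM_\sigma \cap \Omega \]
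for all small $\sigma$. These leaves fill a neighborhood of $(\bOh,0)$, and $\zeta(\bOh,0) = 2n/R^2$. So the upper and lower limits of $q$ at the origin differ by at most $C/R$. Since $R$ was arbitrary, the claim follows.
\end{proof}

By Claim \ref{clai:limit}, $u_t$ extends continuously across $\cZ$, with nonzero values there. Since $u$ is Lipschitz and $\cZ$ is null, $u$ is $C^1$. This completes the proof of (a).

Near $(\bOh,0)$, the set $\{u=0\}$ is the graph $t = f(\bx)$ of a continuous function, by Theorem \ref{theo:BL}(a). The tangent flow is unique, and its support is the graph of $-|\mathsf{P}\bx|^2/2k$. Convergence of the rescaled supports gives
\[ f(\bx) = -\frac{|\mathsf{P}\bx|^2}{2k} + o(|\bx|^2), \]
as in \cite{CM16}. Since $u_t$ is continuous and $u(\bx,f(\bx)) = 0$, we obtain
\[ u(\bx,0) = -\big(u_t(\bOh,0)+o(1)\big) f(\bx) = u_t(\bOh,0) \, \frac{|\mathsf{P}\bx|^2}{2k} + o(|\bx|^2). \]
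Thus $\lambda^{-2}u(\lambda\bx,0)$ converges locally uniformly to this quadratic polynomial as $\lambda \to 0$. These functions are locally bounded in $C^{1,1}$ by (a), so their gradients converge locally uniformly as well. That is,
\[ \nabla u(\bx,0) = \tfrac1k u_t(\bOh,0) \, \mathsf{P}\bx + o(|\bx|). \]
Finally, $\mathsf{P}$ has rank $k+1$, so $\Delta u-\nabla^2u(e,e) = u_t$ at the origin for every unit vector $e$ in its range. This proves (c). \qed

\end{document}
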